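\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[letterpaper,margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{question}{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title[Shift-like polynomial maps]{Shift-like polynomial maps: transcendental dynamical degrees and fractional degree growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a polynomial endomorphism of $\C^3$ and a polynomial automorphism of $\C^4$ whose largest dynamical degree is transcendental. Neither exists in lower dimension. In the same dimensions we give maps whose second degrees grow like $\sqrt n\,4^n$. Every positive rational number, and also $\log 2/\log 3$, occurs as the exponent of $n$ in the degree growth of some polynomial map.
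\end{abstract}

\maketitle

\section{Introduction}

The ergodic theory of a rational map is expected to be governed by its dynamical degrees \cite{Gu}. In most cases where these have been computed, an integer matrix is responsible for them. For instance, Pujals and Roeder \cite{PR} showed that the first dynamical degree of a two-dimensional Blaschke product is the leading eigenvalue of its matrix of degrees. Growth that comes from a matrix has two features: the exponential rate is algebraic, and the correction to it is an integer power of $n$.

The first feature is known to fail for some rational maps with poles \cite{BDJ}. We show that both fail for polynomial maps, and even for tame polynomial automorphisms defined over $\Z$.

Our examples come from scalar recurrences. Let $Q(u,x_1,\dots,x_m)$ be a polynomial that is monic of degree $d$ in $x_1$, and put
\begin{align*}
f_Q(u,x_1,\dots,x_m)&=\big(u,x_2,\dots,x_m,\;Q(u,x_1,\dots,x_m)\big),\\
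F_Q(u,x_0,x_1,\dots,x_m)&=\big(u,x_1,\dots,x_m,\;x_0+Q(u,x_1,\dots,x_m)\big).
\end{align*}
Here $u$ is a single variable, which may be absent; accordingly we set $N=m+1$ or $N=m$. Then $f_Q$ is a finite endomorphism of $\C^N$ of topological degree $d$, and $F_Q$ is a tame automorphism of $\C^{N+1}$. We call these maps \emph{shift-like}, borrowing the term from \cite{BP}.

For a dominant rational map $g$ of $\PP^N$, let $\deg_p(g)$ be the degree of the strict preimage of a general linear subspace of codimension $p$. The \emph{dynamical degrees}
\[
\lambda_p(g)=\lim_{n\to\infty}\deg_p(g^n)^{1/n}
\]
exist, and $\max_p\log\lambda_p(g)$ bounds the topological entropy \cite{RS,DS}. We write $a_n\asymp b_n$ if $a_n/b_n$ stays between two positive constants for $n\ge1$.

\begin{prob}\label{PROB}
Do the degrees of a dominant polynomial map $g$ grow like the powers of an integer matrix? The problem has two parts.
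\begin{itemize}
\item \textbf{Algebraicity:} \emph{is $\lambda_p(g)$ algebraic?} Favre and Jonsson proved this for all polynomial maps of $\C^2$ \cite{FJ1}. Dang and Favre proved it for all dynamical degrees of polynomial automorphisms of $\C^3$, and conjectured it for $\lambda_1$ in every dimension \cite{DaF}; see \cite{AX} for recent work on $\lambda_1$. Transcendental dynamical degrees were found by Bell, Diller and Jonsson \cite{BDJ}, and then for birational maps in \cite{BDJK,Su}. Those examples are built from monomial maps with negative exponents and are not polynomial.

\item \textbf{Integrality:} \emph{is $\deg_p(g^n)\asymp n^\ell\lambda_p(g)^n$ for an integer $\ell$?} This holds for polynomial maps of $\C^2$ \cite{FJ2}, and also for birational maps of surfaces \cite{DF}. For arbitrary rational maps and $p=1$, integrality of the exponent is part of a conjecture of Silverman \cite[Conj.~2]{Si}. Hu \cite{Hu} recently proved for all rational maps of $\PP^N$ that $\deg_p(g^n)=O(n^{2p(N-p)}\lambda_p^n)$, and that $\ell=0$ when $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$. His method does not decide which exponents occur.
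\end{itemize}
\end{prob}

\begin{rmk}
Both answers are positive, for every $p$, for holomorphic endomorphisms of projective manifolds (by linear algebra on cohomology) and for monomial maps \cite{FW,Lin}.
\end{rmk}

We answer both parts negatively. In \S\ref{SEC:TECHNIQUE} we express $\deg_{N-1}(f_Q^n)$ as a sum over a tree of Puiseux series. In \S\ref{SEC:AUT} we give a criterion under which $F_Q$ has the same growth. The examples then fall into two cases.

In \S\ref{SEC:DOMINANT} one dynamical degree exceeds all the others.

\begin{thm}\label{THM:TRANS}
Let
\[
Q(x,y,z)=(x^{10}+x^5z^5+y^{10}+y^3z^5)(x^3+x^2z+y^3)(x^3+y^2)(x+y^2).
\]
The endomorphism $f$ of $\C^3$ and the automorphism $F$ of $\C^4$ given by
\[
f(x,y,z)=(y,z,Q(x,y,z)),\qquad F(w,x,y,z)=(x,y,z,w+Q(x,y,z))
\]
have the same second dynamical degree $\lambda\approx17.095$, and $\lambda$ is transcendental. All their other dynamical degrees are at most $17$.
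\end{thm}

By \cite{FJ1} and \cite{DaF}, both dimensions are the smallest possible. In higher dimension, every intermediate degree that is not a first degree of the map or of its inverse can be transcendental.

\begin{cor}\label{COR:TRANS}
For each $N\ge3$ there is a polynomial endomorphism of $\C^N$ with $\lambda_2,\dots,\lambda_{N-1}$ transcendental. For each $N\ge4$ there is a polynomial automorphism of $\C^N$ with $\lambda_2,\dots,\lambda_{N-2}$ transcendental.
\end{cor}

In \S\ref{SEC:EQUAL} the largest dynamical degrees coincide, as they do in Case III of \cite{PR}.

\begin{thm}\label{THM:SQRT}
Let $Q(u,x,y)=(x^2+uxy+2y^2+u^2y)^2$. The endomorphism $f_Q$ of $\C^3$ and the automorphism $F_Q$ of $\C^4$ satisfy
\[
\deg_2(f_Q^n)=\Big(\sqrt{2n/\pi}+O(1)\Big)4^n,\qquad \deg_2(F_Q^n)\asymp\sqrt n\,4^n .
\]
\end{thm}

\begin{thm}\label{THM:EXP}
For any integers $2\le a<b$ there is a finite polynomial endomorphism $g$ of $\C^4$, defined over $\Z$, such that
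\[
\deg_3(g^n)\asymp n^{\log a/\log b}\,(ab+a)^n .
\]
\end{thm}

Thus the exponent, too, can be transcendental: take $a=2$ and $b=3$ and apply the Gelfond--Schneider theorem.

\begin{cor}\label{COR:EXP}
For every rational $\ell>0$ there are a polynomial map $g$ and an index $p$ with $\deg_p(g^n)\asymp n^\ell\lambda_p(g)^n$.
\end{cor}

To our knowledge, these are the first polynomial maps with a transcendental dynamical degree, and the first rational maps of any kind with a non-integral exponent. They all concern $p\ge2$, so they do not contradict the two conjectures on first degrees mentioned above.

The mechanism is branching. The image of a line under $f_Q^n$ has one Puiseux branch at infinity, but its preimage has $d^n$. We choose $Q$ so that the orders of growth of these branches follow a Markov chain with infinitely many states. Theorem \ref{THM:SQRT} is then a central limit theorem, and Theorem \ref{THM:EXP} is an estimate for extreme values. As in \cite{BDJ}, the number $\lambda$ solves a renewal equation. Ours involves a Mahler function, and Appendix \ref{APP} deduces the transcendence statement we need from Mahler's theorem.

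\section{A technique for computing degrees}\label{SEC:TECHNIQUE}

Computing a degree by counting poles along a general line is a familiar idea; compare \cite{FJ1,Ha}. We apply it to preimages of the line. Symbolic dynamics at infinity for maps of $\C^2$ appears in \cite{DDS}.

Let $\K$ be the algebraically closed field of complex Puiseux series in $1/\tau$. If $x\in\K$ has leading term $c\tau^r$, we call $\delta(x)=r$ the \emph{size} of $x$ and $c$ its leading coefficient. We set $\delta(0)=-\infty$, so $-\delta$ is a valuation. For $q\in\K^N$ put
\[
\|q\|=\max\{0,\delta(q_1),\dots,\delta(q_N)\}.
\]
An affine parametrization $p=\mathbf a\tau+\mathbf b$ of a line in $\C^N$ is a point of $\K^N$.

Let $h=(h_1,\dots,h_r)$ be a tuple of polynomials on an affine space, and let $W$ be a smooth projective compactification on which $h$ extends to a morphism to $\PP^r$. We write $D(h)$ for the pull-back of the hyperplane at infinity. This divisor is nef. Its coefficient along a prime divisor is the largest pole order of the $h_i$ there, or $0$ if there is no pole. Intersection numbers of such divisors do not depend on $W$ and are monotone in each factor. For a dominant polynomial map $g$ of $\C^N$ we have $\deg_p(g)=D(g)^p\cdot D(\mathrm{id})^{N-p}$.

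\begin{lem}\label{LEM:SUM}
Let $g:\C^N\to\C^N$ be a finite polynomial map, and let $p\in\K^N$ parametrize a line from a suitable Zariski open dense set. Then the fibre of $g$ over $p$ is reduced and
\[
\deg_{N-1}(g)=\sum_{q\in\K^N,\ g(q)=p}\|q\| .
\]
\end{lem}

\begin{proof}
By Bertini's theorem, the preimage in $W$ of a general line is a smooth curve $C$ of class $D(g)^{N-1}$ with no component at infinity. Since $g$ is finite, $\tau$ is non-constant on each component of $C$, and its poles are exactly the points of $C$ at infinity. Consider a point where $\tau$ has a pole of order $e$ and $D(\mathrm{id})|_C$ has multiplicity $k$. It gives $e$ solutions $q\in\K^N$ of $g(q)=p$, each with $\|q\|=k/e$. Every solution arises once in this way, so the sum equals $D(\mathrm{id})\cdot C$.
\end{proof}

\begin{lem}\label{LEM:NEWTON}
Let $P\in\K[x]$ be monic, and let $\eta\in\K$ satisfy $\delta(\eta)<\delta(P(0))$. Then the roots of $P$ and of $P-\eta$ have the same leading terms, counted with multiplicity.
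\end{lem}

\begin{proof}
The leading terms of the roots are determined by the Newton polygon and the polynomials attached to its edges. These depend only on the leading terms of the coefficients.
\end{proof}

From now on we assume that there is a number $B$, with $1\le B<d$, such that the coefficient of $x_1^{d-j}$ in $Q$ has total degree at most $Bj$ for every $j$. For $p=(u,y_1,\dots,y_m)\in\K^N$ put
\[
Q_p(x)=Q(u,x,y_1,\dots,y_{m-1}),
\]
and let $T(p)$ be the maximum of $\|p\|$ and the sizes of the roots of $Q_p$.

\begin{defn}
A set $S\subset\K^N$ is a \emph{trap} for $Q$ if it contains parametrizations of a Zariski dense set of lines, and each $p=(u,y_1,\dots,y_m)\in S$ satisfies:
\begin{itemize}
\item[(T1)] every coordinate of $p$ has positive size;
\item[(T2)] $\delta(Q_p(0))>B\,T(p)$;
\item[(T3)] $(u,x,y_1,\dots,y_{m-1})\in S$ whenever $x$ has the same leading term as a root of $Q_p$.
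\end{itemize}
\end{defn}

The preimages of $p$ under $f_Q$ are the points $(u,x,y_1,\dots,y_{m-1})$ with $Q_p(x)=y_m$. If $p$ lies in a trap, then (T2) and Lemma \ref{LEM:NEWTON} show that these $d$ values of $x$ have the leading terms of the $d$ roots of $Q_p$. By (T3) the preimages lie in the trap again. Hence \emph{the sum in Lemma \ref{LEM:SUM} for $f_Q^n$ can be computed from the roots of the factors of $Q$, ignoring the last coordinate at each step.}

For the corollaries we also use
\begin{equation}\label{EQN:PRODUCT}
\deg_p\big((g\times h)^n\big)\asymp\sum_{i+j=p}\deg_i(g^n)\deg_j(h^n).
\end{equation}
This follows by expanding the intersection numbers on a product of projective spaces, since a change of birational model or polarization alters degrees by a bounded factor \cite[Thm.~1]{Da}.

\section{Computation of degrees for shift-like automorphisms}\label{SEC:AUT}

\begin{prop}\label{PROP:TRANSFER}
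If $Q$ has a trap, then $\deg_{N-1}(F_Q^n)\asymp\deg_{N-1}(f_Q^n)$.
\end{prop}

The proof has three steps. In \S\ref{SUB:CHAINS} we join the recurrences for $f_Q$ and $F_Q$ by a parameter and bound their solutions. In \S\ref{SUB:DEFORM} we show that the sums of sizes do not depend on the parameter. In \S\ref{SUB:BOUNDS} we compare these sums with the degrees of $F_Q^n$.

\subsection{A bound for solutions of the recurrence}\label{SUB:CHAINS}

Fix $n\ge0$ and $c\in\C$. An \emph{$\varepsilon$-chain} is a sequence $(u;s_0,\dots,s_{n+m})$ in a field containing $\C$ such that $s_{n+m}=c$ and
\begin{equation}\label{EQN:CHAIN}
Q(u,s_{k+m},\dots,s_{k+1})=s_k-\varepsilon s_{k+m+1}\qquad(0\le k<n).
\end{equation}
Put $p_k=(u,s_{k+m-1},\dots,s_k)$, so that the left side is $Q_{p_k}(s_{k+m})$. Each pair $(\varepsilon,p_n)$ determines exactly one chain, and $p_0=\Phi_{n,\varepsilon}(p_n)$ is a polynomial function of $(\varepsilon,p_n)$. We have $\Phi_{n,0}=f_Q^n$, while $1$-chains are orbit segments of $F_Q$.

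\begin{lem}\label{LEM:APRIORI}
Let $-\delta$ be a real valuation on the field, trivial on $\C$, and define $\|\cdot\|$ as before. If $\delta(\varepsilon)\le0$, then every $\varepsilon$-chain satisfies
\[
\delta(s_{k+m})\le B\|p_k\|\qquad(0\le k\le n).
\]
\end{lem}

\begin{proof}
This is clear for $k=n$. Suppose it holds for $k+1$ but not for $k$. Then $r=\delta(s_{k+m})$ is positive and equals $\|p_{k+1}\|$. By the choice of $B$, the left side of \eqref{EQN:CHAIN} has size $dr$. The right side has size at most $\max\{\|p_k\|,Br\}<dr$, a contradiction.
\end{proof}

\subsection{Independence of the parameter}\label{SUB:DEFORM}

\begin{lem}\label{LEM:DEFORM}
If $Q$ has a trap, then for all $n$ and $c$,
\[
N^{-1}\deg_{N-1}(f_Q^n)\le\deg_{N-1}(\Phi_{n,1})\le N\deg_{N-1}(f_Q^n).
\]
\end{lem}

\begin{proof}
Consider the polynomial self-map $\Phi(\varepsilon,q)=(\varepsilon,\Phi_{n,\varepsilon}(q))$ of $\C^{N+1}$. By Lemma \ref{LEM:APRIORI}, a chain with $\delta(\varepsilon)\le0$ and $\|p_0\|=0$ has $\|p_n\|=0$. The valuative criterion shows that $\Phi$ is proper, hence finite. A finite map between smooth varieties of the same dimension is flat. So the norm under $\Phi$ of the $i$-th coordinate $q_i$ is a polynomial $R_i$, and for all $(\varepsilon,p)\in\K^{N+1}$,
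\begin{equation}\label{EQN:NORM}
R_i(\varepsilon,p)=\prod_{\Phi_{n,\varepsilon}(q)=p}q_i ,
\end{equation}
where the solutions are counted with multiplicity.

Choose $p$ in the trap $S$ so that Lemma \ref{LEM:SUM} applies to both $\Phi_{n,0}$ and $\Phi_{n,1}$. We claim that every $\varepsilon$-chain in $\K$ with $p_0=p$ and $\delta(\varepsilon)\le0$ has all its $p_k$ in $S$.

Suppose that $p_k\in S$ with $k<n$, and let $r=\delta(s_{k+m})$. If $r>T(p_k)$, then $r$ exceeds the size of every root of $Q_{p_k}$, so the left side of \eqref{EQN:CHAIN} has size $dr$. Also $\|p_{k+1}\|=r$, so by Lemma \ref{LEM:APRIORI} the right side has size at most $Br$. This is impossible, and therefore $\|p_{k+1}\|\le T(p_k)$. Using Lemma \ref{LEM:APRIORI} again, together with (T2),
\[
\delta(s_k-\varepsilon s_{k+m+1})\le B\,T(p_k)<\delta(Q_{p_k}(0)).
\]
Now Lemma \ref{LEM:NEWTON} and (T3) give $p_{k+1}\in S$, which proves the claim.

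By (T1) and \eqref{EQN:NORM}, the polynomial $R_i(\cdot,p)\in\K[\varepsilon]$ is non-zero and all its roots $\varepsilon_j$ have positive size. Hence $\delta(1-\varepsilon_j)=\delta(\varepsilon_j)$, and so $\delta(R_i(1,p))=\delta(R_i(0,p))$. Summing over $i$, we find that
\[
\sum_{\Phi_{n,\varepsilon}(q)=p}\ \sum_{i=1}^N\delta(q_i)
\]
has the same value at $\varepsilon=0$ and at $\varepsilon=1$. By (T1), the inner sum lies between $\|q\|$ and $N\|q\|$. Lemma \ref{LEM:SUM} finishes the proof.
\end{proof}

\subsection{Lower and upper bounds}\label{SUB:BOUNDS}

\begin{proof}[Proof of Proposition \ref{PROP:TRANSFER}]
Define polynomials $s_k$ on $\C^{N+1}$ by $F_Q^{-k}=(u,s_{k+m},\dots,s_k)$. They satisfy \eqref{EQN:CHAIN} with $\varepsilon=1$. Fix $n\ge m$, and choose a compactification $W$ of $\C^{N+1}$ on which the divisors
\[
L_k=D(F_Q^{-k}),\qquad M_k=D(p_k),\qquad H_k=D(s_k),\qquad U=D(u)
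\]
are defined for all $k\le n+m$. If $u$ is absent, put $U=0$. Changing coordinates by $F_Q^n$ gives
\[
\deg_{N-1}(F_Q^n)=L_0^{N-1}\cdot L_n^2 .
\]

Let $j\le n$. For general $c$, the fibre $W_c$ of $s_{j+m}:W\to\PP^1$ is linearly equivalent to $H_{j+m}$, and it is a smooth compactification of the hypersurface $\{s_{j+m}=c\}$. This hypersurface is an affine space with coordinates $p_j$, on which $p_0=\Phi_{j,1}(p_j)$. By Lemma \ref{LEM:DEFORM},
\[
e_j:=M_0^{N-1}\cdot M_j\cdot H_{j+m}=\deg_{N-1}(\Phi_{j,1})\asymp\deg_{N-1}(f_Q^j).
\]
Since $M_0\le L_0$, $M_n\le L_n$ and $H_{n+m}\le L_n$, we get the lower bound $\deg_{N-1}(F_Q^n)\ge e_n$.

For the upper bound, use $L_n\le U+H_n+\dots+H_{n+m}$. Each summand is pulled back from a curve, so its square vanishes. Each product of two distinct summands can be written as $H_{j+m}\cdot H'$, where $n-m\le j\le n$ and $H'$ is one of $U,H_j,\dots,H_{j+m-1}$. In particular $H'\le M_j$. Therefore
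\[
L_0^{N-1}\cdot L_n^2\le2(m+1)\sum_{j=n-m}^{n}L_0^{N-1}\cdot M_j\cdot H_{j+m}.
\]
Apply Lemma \ref{LEM:APRIORI}, with $k=0$, to the order of pole along each prime divisor of $W_c$. It gives $L_0|_{W_c}\le B\,M_0|_{W_c}$, so the $j$-th term of the sum is at most $B^{N-1}e_j$.

Finally, $\|f_Q(q)\|\le\deg_1(f_Q)\|q\|$ for all $q$. By Lemma \ref{LEM:SUM} this gives
\[
\deg_{N-1}(f_Q^j)\le\deg_1(f_Q)\deg_{N-1}(f_Q^{j+1}).
\]
Hence each of $e_{n-m},\dots,e_n$ is $O(\deg_{N-1}(f_Q^n))$.
\end{proof}

\section{Case I: A dominant degree}\label{SEC:DOMINANT}

We prove Theorem \ref{THM:TRANS}. Here $u$ is absent, $N=m=3$, and
\[
Q=(x^{10}+x^5z^5+y^{10}+y^3z^5)(x^3+x^2z+y^3)(x^3+y^2)(x+y^2),
\]
so $d=17$ and we may take $B=2$.

\subsection{The trap}

Call a pair $(\alpha,\beta)$ of positive numbers \emph{flat} if $\beta\le\alpha$. Otherwise call $\gamma=\beta-\alpha$ its \emph{gap} and $\sigma=\alpha/\gamma$ its \emph{type}. The pair is \emph{admissible} if it is flat or its type belongs to $\{\frac32,2,3,4,\dots\}$. An admissible pair satisfies $\beta\le\frac53\alpha$. Let
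\[
S=\big\{(y,z,w)\in\K^3:\ (\delta(y),\delta(z))\text{ is admissible and }0<\delta(w)\le\tfrac53\delta(z)\big\}.
\]
The type and gap of a point of $S$ are those of $(\alpha,\beta)=(\delta(y),\delta(z))$.

\begin{lem}\label{LEM:TRAP}
The set $S$ is a trap. For $p\in S$, the roots of $Q_p$ have the following sizes, with multiplicities in brackets:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{factor}&p\text{ flat}&p\text{ not flat}\\ \hline
x^{10}+x^5z^5+y^{10}+y^3z^5&\alpha\ [10]&\beta\ [5],\quad\max\{\alpha-\gamma,\frac35\alpha\}\ [5]\\
x^3+x^2z+y^3&\alpha\ [3]&\beta\ [1],\quad\alpha-\frac12\gamma\ [2]\\
x^3+y^2&\frac23\alpha\ [3]&\frac23\alpha\ [3]\\
x+y^2&2\alpha\ [1]&2\alpha\ [1]
\end{array}
\]
\end{lem}

\begin{proof}
The terms $y^{10}$ and $y^3z^5$ have equal size only for type $\frac52$, which is not admissible. So their sum has size $\max\{10\alpha,3\alpha+5\beta\}$. Every other coefficient of the four factors is a monomial, and the table is read off from the Newton polygons. In particular,
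\begin{equation}\label{EQN:CONST}
\delta(Q_p(0))=17\alpha+\max\{0,5\beta-7\alpha\}.
\end{equation}
Since $T(p)\le\frac{25}9\alpha$, this gives (T2). Condition (T1) is clear, and a general line has sizes $(1,1,1)$, so it lies in $S$.

For (T3), the last coordinate of $(x,y,z)$ has size $\beta\le\frac53\alpha$, so we need only check that $(\delta(x),\alpha)$ is admissible. It is flat for the entries $\alpha$, $\beta$ and $2\alpha$ of the table. Since $\alpha-\gamma>\frac35\alpha$ exactly when $\sigma>\frac52$, the other entries give
\begin{equation}\label{EQN:MOVES}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
\delta(x)&\text{occurs when}&\text{multiplicity}&\text{new type}&\text{new gap}\\ \hline
\alpha-\gamma&\sigma\ge3&5&\sigma-1&\gamma\\
\frac35\alpha&\sigma\in\{\frac32,2\}&5&\frac32&\frac25\sigma\gamma\\
\alpha-\frac12\gamma&p\text{ not flat}&2&2\sigma-1&\frac12\gamma\\
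\frac23\alpha&\text{always}&3&2&\frac13\alpha
\end{array}
\end{equation}
All the new types are admissible.
\end{proof}

\subsection{The renewal equation}

Let $p$ parametrize a general line, and count the points of $f^{-n}(p)$ with multiplicity. Let $Y_n$ be the sum of $\alpha$ over these points. Let $b_n$ be the sum of the gaps of the points of type $\frac32$. For $k\ge1$, let $c_{k,n}$ be the sum of the gaps of the points of type $k+1$. On $S$ we have $\alpha\le\|q\|\le\frac{25}9\alpha$, so Lemma \ref{LEM:SUM} and Proposition \ref{PROP:TRANSFER} give
\begin{equation}\label{EQN:DEGY}
\deg_2(F^n)\asymp\deg_2(f^n)\asymp Y_n .
\end{equation}

The sizes of the roots add up to \eqref{EQN:CONST}. The second term there is $\gamma$ for type $2$, is $2\gamma$ for type $\frac32$, and vanishes otherwise. Together with \eqref{EQN:MOVES}, this yields
\begin{align*}
Y_{n+1}&=17Y_n+c_{1,n}+2b_n,\\
b_{n+1}&=4c_{1,n}+3b_n,\\
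c_{1,n+1}&=5c_{2,n}+b_n+Y_n,\\
c_{k,n+1}&=5c_{k+1,n}+c_{k/2,n}\qquad(k\ge2),
\end{align*}
where $c_{k/2,n}=0$ for odd $k$. Initially $Y_0=1$ and $b_0=c_{k,0}=0$.

Let $\mathbf e_1,\mathbf e_2,\dots$ be the standard basis of $\ell^1$, put $\mathbf e_0=0$, and define an operator of norm $6$ by
\begin{equation}\label{EQN:A}
A\mathbf e_k=5\mathbf e_{k-1}+\mathbf e_{2k}.
\end{equation}
Let $\varphi(t)$ be the first coordinate of $(1-tA)^{-1}\mathbf e_1$. This power series has non-negative coefficients, and $1\le\varphi(t)\le(1-6t)^{-1}$ for $0\le t<\frac16$. The following fact is proved in Appendix \ref{APP}.

\begin{prop}\label{PROP:MAHLER}
If $t\in(0,\frac16)$ is algebraic, then $\varphi(t)$ is transcendental.
\end{prop}

\begin{proof}[Proof of Theorem \ref{THM:TRANS}]
The vectors $\mathbf c_n=(c_{k,n})_k$ satisfy $\mathbf c_{n+1}=A\mathbf c_n+(Y_n+b_n)\mathbf e_1$. So the generating series $\hat Y,\hat b,\hat c$ of $Y_n,b_n,c_{1,n}$ satisfy
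\[
\hat c=t\varphi\,(\hat Y+\hat b),\qquad(1-3t)\hat b=4t\hat c,\qquad(1-17t)\hat Y=1+t(\hat c+2\hat b).
\]
Eliminating $\hat b$ and $\hat c$, we obtain
\[
\hat Y(t)=\frac1{1-17t-\psi(t)},\qquad\psi(t)=\frac{t^2(1+5t)\varphi(t)}{1-3t-4t^2\varphi(t)} .
\]
The series $\psi$ is non-zero and has non-negative coefficients, with $\psi(0)=0$. It converges at $t=\frac1{17}$, because $3t+4t^2\varphi(t)<1$ there. Hence $17t+\psi(t)=1$ has exactly one solution $t_0\in(0,\frac1{17})$, and this solution is simple. Taking real parts shows that there is no other solution with $|t|\le t_0$. It follows that $Y_n\sim Ct_0^{-n}$ for some $C>0$. By \eqref{EQN:DEGY},
\[
\lambda_2(F)=\lambda_2(f)=\lambda:=1/t_0>17 .
\]

The equation for $t_0$ can be rewritten as
\[
\varphi(t_0)=\frac{(1-17t_0)(1-3t_0)}{t_0^2\,(5-63t_0)} .
\]
If $t_0$ were algebraic, then $\varphi(t_0)$ would be algebraic, contrary to Proposition \ref{PROP:MAHLER}. So $\lambda$ is transcendental. Its approximate value is obtained from $\varphi(t)=1+5t^2+25t^4+125t^5+\cdots$.

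It remains to bound the other degrees. With weights $(1,8,64)$ on $(x,y,z)$, the weighted degree of $Q$ is $344+66+16+16\le8^3$. By induction, the coordinates of $f^n$ and of $F^n$ have degree $O(8^n)$, so $\lambda_1\le8$ for both maps. With weights $(17^2,17,1)$, the weighted degree of $Q$ is $17^3$. The same induction gives $\lambda_3(F)=\lambda_1(F^{-1})\le17$. Finally, $\lambda_3(f)=17$ and $\lambda_4(F)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:TRANS}]
Take the product of $f$, or of $F$, with an identity map. By \eqref{EQN:PRODUCT}, each of the listed degrees equals $\lambda$.
\end{proof}

\begin{rmk}
The sequences $\deg_2(f^n)$ and $\deg_2(F^n)$ satisfy no linear recurrence, even with polynomial coefficients. Such a recurrence could be taken over $\Q$, and the generating series would then have only algebraic singularities.
\end{rmk}

\begin{rmk}
Since $\lambda_2$ is strictly dominant, Guedj's conjecture \cite[Conj.~3.2]{Gu} predicts that $f$ and $F$ have topological entropy $\log\lambda$. We do not prove this here. For maps from \cite{BDJ}, the corresponding equality is due to Diller and Roeder \cite{DR}.
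\end{rmk}

\section{Case II: Equal degrees}\label{SEC:EQUAL}

Here $u$ is present, $m=2$ and $N=3$. We parametrize lines by $u=\tau$. In these examples two terms of a coefficient can have equal size, and we rule out cancellation by keeping track of leading coefficients.

\subsection{The exponent one half}

\begin{proof}[Proof of Theorem \ref{THM:SQRT}]
We have $Q=\big(x^2+uyx+y(2y+u^2)\big)^2$, so $d=4$ and we may take $B=2$. Let $S$ be the set of points $(\tau,y,z)$ such that
\begin{itemize}
\item $\alpha=\delta(y)$ is a positive integer and $0<\delta(z)\le\alpha+1$;
\item the leading coefficient $\kappa$ of $y$ satisfies $|\kappa|\ge1$.
\end{itemize}
This set contains parametrizations of a non-empty open set of lines, in the Euclidean topology.

Let $p\in S$. The leading coefficient of $2y+u^2$ is $1$, $2\kappa+1$ or $2\kappa$ according as $\alpha=1$, $\alpha=2$ or $\alpha>2$. In each case it has modulus at least $1$, and $\delta(2y+u^2)=\max\{\alpha,2\}$. By the Newton polygon, $Q_p$ has two double roots, whose leading terms are those of
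\[
-uy\qquad\text{and}\qquad-(2y+u^2)/u .
\]
Their sizes are $\alpha+1$ and $\max\{\alpha-1,1\}$, and their leading coefficients have modulus at least $1$. This gives (T3). Also $T(p)=\alpha+1$ and $\delta(Q_p(0))\ge2\alpha+4$, which gives (T2). So $S$ is a trap.

Start from a general line in $S$ and choose successive preimages $q_n$ uniformly at random. The corresponding sizes $\alpha_n$ form a Markov chain. It starts at $1$ and moves from $\alpha$ to $\alpha+1$ or to $\max\{\alpha-1,1\}$, each with probability $\frac12$. Hence $\alpha_n-\frac12$ has the law of $|\frac12+Z_n|$, where $Z_n$ is the simple random walk on $\Z$ started at $0$. We have $\alpha_n\le\|q_n\|\le\alpha_n+1$ and $\E|Z_n|=\sqrt{2n/\pi}+O(1)$. So Lemma \ref{LEM:SUM} gives
\[
\deg_2(f_Q^n)=4^n\,\E\|q_n\|=\Big(\sqrt{2n/\pi}+O(1)\Big)4^n .
\]
The statement about $F_Q$ follows from Proposition \ref{PROP:TRANSFER}.
\end{proof}

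\begin{rmk}
For fixed $u$, the plane map $(x,y)\mapsto(y,Q(u,x,y))$ has $\lambda_1=\lambda_2=4$. Thus $f_Q$ is a one-parameter family of maps from Case III of \cite{PR}. The equality of the two degrees appears above as the absence of drift in the walk.
\end{rmk}

\subsection{Other exponents}

\begin{proof}[Proof of Theorem \ref{THM:EXP}]
Put $\ell=\log a/\log b$ and
\[
Q(u,x,y)=(x+2y^a)^a\,(x^a+y+u^a)^b,\qquad g(u,x,y,v)=\big(f_Q(u,x,y),\,v+x\big).
\]
Then $g$ is finite of degree $d=ab+a$, and we may take $B=a$. Set $\rho_0=1$ and $\rho_j=2^{a^{j-1}}$ for $j\ge1$. Let $S$ be the set of points $(\tau,y,z)$ such that, for some integer $j\ge0$ called the \emph{level},
\begin{itemize}
\item $\delta(y)=a^j$ and $0<\delta(z)\le a^{j+1}$;
\item the leading coefficient $\kappa$ of $y$ satisfies $|\kappa|\ge\rho_j$.
\end{itemize}
Again $S$ contains parametrizations of a non-empty open set of lines.

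The root $-2y^a$ of $Q_p$ has multiplicity $a$, size $a^{j+1}$, and leading coefficient of modulus at least $\rho_{j+1}$. The other $ab$ roots satisfy $x^a=-(y+u^a)$. If $j\ge2$, they have size $a^{j-1}$ and leading coefficients of modulus $|\kappa|^{1/a}\ge\rho_{j-1}$. If $j\le1$, they have size $1$ and leading coefficients of modulus at least $1$; for $j=1$ this uses $|\kappa+1|\ge1$. Moreover $T(p)=a^{j+1}$ and $\delta(Q_p(0))>a^{j+2}$. So $S$ is a trap.

Start from a general line in $\C^4$ whose projection lies in $S$, and choose successive preimages $q_k=(\tau,y_k,y_{k-1},v_k)$ under $g$ uniformly at random. The levels $J_k$ form a Markov chain with $J_0=0$. It moves from $j$ to $j+1$ with probability $1/(b+1)$, and otherwise to $\max\{j-1,0\}$. Furthermore
\begin{equation}\label{EQN:RECORD}
v_n=v_0-y_1-\dots-y_n,\qquad\delta(v_0)=1,\qquad\delta(y_k)=a^{J_k}.
\end{equation}
By Lemma \ref{LEM:SUM}, we must show that $\E\|q_n\|\asymp n^\ell$.

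\emph{Upper bound.} The stationary law of the chain gives mass $b^{-j}$ to $[j,\infty)$. The chain is monotone and starts at its lowest state, so $J_k\ge j$ has probability at most $b^{-j}$. By \eqref{EQN:RECORD} we have $\|q_n\|\le\max_{k\le n}a^{J_k}$. Since $1<a<b$,
\[
\E\|q_n\|\le\sum_{j\ge0}a^j\min\{1,nb^{-j}\}=O(n^\ell).
\]

\emph{Lower bound.} Choose $j$ with $b^{j-1}\le n<b^j$. Cut the path at its visits to $0$. The resulting excursions are independent and identically distributed, with finite mean length $L$. By the gambler's ruin formula, an excursion reaches level $j$ with probability
\[
r=\frac1{b+1}\cdot\frac{b-1}{b^j-1}\asymp\frac1n .
\]
Given that it reaches $j$, it steps down at once and does not return to $j$ with probability at least $\frac b{b+1}(1-\frac1b)\ge\frac12$.

Put $n'=\lfloor n/(2L)\rfloor$. Consider the event that exactly one of the first $n$ excursions reaches level $j$, that it is among the first $n'$, and that it visits level $j$ only once. This event has probability at least $\frac12n'r(1-r)^{n-1}$, which is bounded below by a positive constant for large $n$. By the law of large numbers, the first $n'$ excursions end by time $n$ with probability tending to $1$.

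When both events occur, exactly one term of the sum in \eqref{EQN:RECORD} has size $a^j$, and all the others are smaller. Then $\|q_n\|\ge\delta(v_n)=a^j>n^\ell$. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:EXP}]
Write $\ell=ki/j$ with positive integers $k$ and $i<j$. Let $g$ be the map of Theorem \ref{THM:EXP} with $a=2^i$ and $b=2^j$, and let $G$ be the product of $k$ copies of $g$. By \eqref{EQN:PRODUCT},
\[
\deg_{3k}(G^n)\asymp\sum_{p_1+\dots+p_k=3k}\deg_{p_1}(g^n)\cdots\deg_{p_k}(g^n).
\]
The function $p\mapsto\log\deg_p(g^n)$ is concave by the Khovanskii--Teissier inequalities \cite[\S1.6]{La}. So the largest term is $\deg_3(g^n)^k\asymp n^\ell(ab+a)^{kn}$.
\end{proof}

\begin{question}
Which real numbers occur as exponents in a given dimension? In dimension three, must the exponent lie in $\frac12\Z$?
\end{question}

\appendix
\section{Transcendence of the values of $\varphi$}\label{APP}

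We use the following case of Mahler's theorem \cite{Ma}. It combines Theorems 1.2 and 1.3 of \cite{Ni}. The first of these treats solutions that are transcendental over $\C(w)$, and the second says that an algebraic solution is rational.

\begin{thm*}[Mahler]
Let $\mathbf k\subset\C$ be a number field. Suppose that $G\in\mathbf k[[w]]$ converges for $|w|<1$, is not a rational function, and satisfies
\[
P_0(w)G(w^2)=P_1(w)G(w)+P_2(w)
\]
with $P_0,P_1,P_2\in\mathbf k[w]$. Let $\xi$ be algebraic with $0<|\xi|<1$, and assume that $P_0P_1$ vanishes at none of the points $\xi^{2^j}$, $j\ge0$. Then $G(\xi)$ is transcendental.
\end{thm*}

\begin{proof}[Proof of Proposition \ref{PROP:MAHLER}]
Suppose that $t\in(0,\frac16)$ and $\varphi=\varphi(t)$ are both algebraic, and let $\mathbf k=\Q(t,\varphi)$. Write $(1-tA)^{-1}\mathbf e_1=(g_1,g_2,\dots)\in\ell^1$, so that $g_1=\varphi$. By \eqref{EQN:A},
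\[
g_1=1+5tg_2,\qquad g_k=5tg_{k+1}+tg_{k/2}\quad(k\ge2),
\]
where $g_{k/2}=0$ for odd $k$. Solving for $g_{k+1}$ shows by induction that every $g_k$ lies in $\mathbf k$. The series $G(w)=\sum_{k\ge1}g_kw^k$ converges for $|w|\le1$, and the recurrence becomes
\begin{equation}\label{EQN:MAHLER}
tw\,G(w^2)=(w-5t)\,G(w)+5t\varphi w-w^2 .
\end{equation}

We check that $G$ is not rational. It is not a polynomial, because $g_{2^j}\ge t^j>0$ for all $j$. If it were rational, it would therefore have a pole $\zeta\ne0$. By \eqref{EQN:MAHLER}, both square roots of a non-zero pole are again poles. So all the $2^j$-th roots of $\zeta$ would be poles, for every $j$, which is impossible.

Mahler's theorem now applies at $\xi=(5t)^2$, since every $\xi^{2^j}$ lies strictly between $0$ and $5t<1$. Hence $G(\xi)$ is transcendental. On the other hand, we may put $w=5t$ in \eqref{EQN:MAHLER}, as in the kernel method of enumerative combinatorics \cite{BMP}. This gives $G(\xi)=5(\varphi-1)\in\mathbf k$, a contradiction.
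\end{proof}

\end{document}
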